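\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[height=9in,width=6.5in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\gh}{\mathfrak g}
\newcommand{\tr}{\mathfrak t}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Existence of a critical point for the random-cluster model\\ below one in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
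\maketitle

\begin{abstract}
For cluster weight $0<q<1$ the FKG inequality fails, and whether the random-cluster model on $\Z^d$ has a critical point has been an open problem. We settle it in high dimensions.

For every $q\in(0,1)$ and all $d\ge d_0(q)$ there is a threshold $p_c$, with $2dp_c=q+O(d^{-1/2})$, that separates the two phases for all boundary conditions. Below $p_c$ connection probabilities decay exponentially. At and below $p_c$ the infinite-volume measure is unique and has no infinite cluster. Above $p_c$ every infinite-volume limit percolates. We also prove the triangle condition and the mean-field exponents $\gamma=1$ and $\delta=2$.

The proof resums a signed polymer expansion as a depth-first search that discards and repeats some of its work. The search is monotone in an external field, in every dimension. A lace expansion and a coupling transfer this information from the field to the edge parameter.
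\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

The random-cluster model weights a percolation configuration by a factor $q$ for each cluster \cite{FK,Grimmett}. When $q\ge1$ it increases stochastically with the edge parameter, so a critical point exists for soft reasons. When $q<1$ this argument is unavailable, and one has to exclude the possibility that percolating and non-percolating phases alternate.

Let $G=(V,E)$ be a finite multigraph, and let $\PP$ be bond percolation on $G$ with parameter $p$. For $B\subseteq V$, let $k_B(\omega)$ be the number of open clusters that do not meet $B$. Put
\begin{equation}\label{eq:rc}
Z(B):=\EE[q^{k_B}],\qquad \phi^B(\omega):=\frac{\PP(\omega)\,q^{k_B(\omega)}}{Z(B)}.
\end{equation}
Thus $\phi^\varnothing$ is the random-cluster measure of $G$, and $\phi^B$ is the measure with $B$ wired.

Write $\Lambda_n=\{-n,\dots,n\}^d$. A \emph{limit measure} on $\Z^d$ is a weak limit of measures $\phi^\varnothing$ on finite multigraphs that agree with $\Z^d$ on larger and larger boxes $\Lambda_n$. This includes free, wired and periodic boundary conditions, and arbitrary boundary partitions. The wired percolation probability is
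\[
\theta(p):=\lim_{n\to\infty}\phi^{\Lambda_n^c}(0\lr\Lambda_n^c).
\]
To introduce a field $h\ge0$, join every vertex to a ghost vertex $\gh$ by an edge of parameter $1-e^{-h}$. The magnetization is
\[
M(p,h):=\lim_{n\to\infty}\phi^{\Lambda_n^c\cup\{\gh\}}\bigl(0\lr\gh\text{ by a path avoiding }\Lambda_n^c\bigr).
\]
Section~\ref{subsec:lattice} shows that both limits exist.

\subsection{The critical point below one}

For $q<1$, each limit measure lies stochastically between Bernoulli percolation with parameters $p$ and $p/(p+q(1-p))$ \cite[Chapter~3]{Grimmett}. The Bernoulli threshold is asymptotic to $1/(2d)$ \cite{Kesten}. In high dimensions this comparison therefore decides the cases $2dp<q-o(1)$ and $2dp>1+o(1)$, and leaves the interval between them untouched. The following statement is recorded as open in \cite{BFO}.

\begin{conjecture}[Existence of a critical point]
Let $d\ge2$ and $q\in(0,1)$. There is $p_c\in(0,1)$ such that no limit measure percolates when $p<p_c$, and every limit measure percolates when $p>p_c$.
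\end{conjecture}

\subsection{Historical background and current status}

Bollob\'as, Grimmett and Janson \cite{BGJ} located the transition on the complete graph for all $q>0$. For $q\le2$ it occurs when $p$ times the degree equals $q$. Park \cite{Park} describes the phase diagram on wired regular trees for $q<1$.

On $\Z^d$, convergent expansions are available for $p$ near $0$ or $1$ \cite{PS}. Beffara, Faipeur and Oke \cite{BFO} enlarged both regions given by the Bernoulli comparison by a positive amount. These are the best bounds that we know on the location of the transition, and they do not show that there is only one. For the forest limit $q\downarrow0$, Bauerschmidt, Crawford and Helmuth \cite{BCH} proved percolation at large edge weight when $d\ge3$.

There has been recent progress on correlation inequalities. Tang and Zhang \cite{TZ} used a signed polymer expansion to prove negative edge correlation on regular graphs of high degree, for fixed $p$. Bencs, Borb\'enyi and Csikv\'ari \cite{BBC} found a polymer representation whose activities are all negative. They deduced locality of the free energy and negative correlation of adjacent edges on every graph. Purbhoo \cite{Purbhoo} proved the adjacent-edge inequality for forests. These results do not give monotonicity in $p$.

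\subsection{The main theorems}

\begin{theorem}\label{thm:main}
For every $q\in(0,1)$ there are $d_0$ and $C$, depending only on $q$, with the following property. For each $d\ge d_0$ there is $p_c$ with
$q\le 2dp_c\le q+Cd^{-1/2}$
such that:
\begin{enumerate}
\item[(i)] If $p\le p_c$, there is exactly one limit measure $\phi_p$, and it has no infinite cluster almost surely.
\item[(ii)] If $p<p_c$, then $\phi_p(0\lr x)$ decays exponentially in $|x|$.
\item[(iii)] If $p>p_c$, every limit measure $\phi$ satisfies $\phi(0\lr\infty)\ge\theta(p)>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:exponents}
In the setting of Theorem~\ref{thm:main}, and with constants depending on $q$ and $d$,
\[
\sum_x\phi_p(0\lr x)\asymp\frac1{p_c-p}\quad(p<p_c),\qquad
M(p_c,h)\asymp\sqrt h\quad(0<h\le1),
\]
and $\theta(p)\le C(p-p_c)$ for $p>p_c$. Moreover,
\[
\sum_{x,y}\phi_{p_c}(0\lr x)\,\phi_{p_c}(x\lr y)\,\phi_{p_c}(y\lr0)<\infty .
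\]
\end{theorem}

We do not obtain the conjecture in low dimensions, and our $d_0$ is not uniform in $q$. Above $p_c$ we prove neither uniqueness of the limit measure, nor monotonicity of $\theta$, nor a linear lower bound on $\theta$.

\subsection{Polymers and the proof strategy}

We start from the method of Tang and Zhang \cite{TZ}. They write each cluster weight as $1+(q-1)$, which turns the model into a signed polymer gas. When they compare partition functions that differ in two places, everything cancels except clusters of polymers touching both. At high degree the surviving terms are governed by paths.

Their expansion is controlled by the Koteck\'y--Preiss criterion, which is unsuited to a critical point. We resum it as a random process. A depth-first search explores the graph. Whenever it completes a piece that has no exit, it discards that piece with probability $1-q$ and tries again. The discarded pieces are polymers, and the weight of a discarded path is exactly the leading term of \cite{TZ}; see Remark~\ref{rem:polymer}. The activities are negative, as in \cite{BBC}. The process is a relative of Wilson's algorithm \cite{Wilson} and of cluster popping \cite{GP,GJ}.

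Suppose that $\theta(p_0)=0$. We must show that every $p<p_0$ is subcritical, and we do so in three steps.

First, the search becomes shorter when the field is increased. An inequality of Aizenman--Barsky type \cite{AB} then shows that its expected length at $p_0$ is finite for every $h>0$. This step works in all dimensions.

Second, in high dimensions a finite expected length implies an infrared bound. Here we adapt the expansion of van der Hofstad and Holmes \cite{HH} and the bootstrap method of the lace expansion \cite{BS,HS}.

Third, we couple the searches with and without one additional arc. As in \cite{TZ}, all contributions cancel unless two parts of the search touch, and the remaining terms are small at high degree. This gives $\partial_pM\ge2d(1-o(1))M\partial_hM$. We then follow a level curve of $M$ from $p_0$ down to $p$.

\subsection{Notation and organization}

Throughout, $q\in(0,1)$ is fixed, $p\in(0,1)$, and
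\[
\tau=1-q,\qquad \lambda=2dp,\qquad a=1-e^{-h},\qquad \eps=d^{-1/2}.
\]
Let $D(x)=\one_{\{|x|=1\}}/(2d)$, let $\delta_0$ be the indicator of the origin, and put $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$. Constants $C,c$ depend only on $q$ unless we say otherwise. We write $B\cup x$ for $B\cup\{x\}$.

Section~\ref{sec:search} constructs the search and proves its monotonicity. Sections~\ref{sec:field}, \ref{sec:infrared} and~\ref{sec:derivative} carry out the three steps. Section~\ref{sec:proof} proves the theorems. Appendix~\ref{sec:index} lists the notation.

\section{Partition functions and discarded trials}\label{sec:search}

Until Section~\ref{subsec:lattice}, $G$ is any finite multigraph, and each edge may have its own parameter.

\subsection{A directed representation}

Let $W\subseteq B\subseteq V$. Let $K_W$ be the set of vertices joined to $W$ by an open path avoiding $B\setminus W$, and let $C_W$ be the set of open edges inside $K_W$.

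Now replace each edge by two opposite arcs, open independently with the parameter of that edge. Define $\vec K_W$ using directed paths towards $W$. Fix an order on $V\setminus B$ and on the arcs leaving each vertex, and run depth-first search through $V\setminus B$ along open arcs. Call a vertex \emph{loose} if no open arc leads from its search subtree to $B$ or to a vertex visited before it. Let $n_B$ be the number of loose vertices.

The next lemma refines a classical comparison of directed and undirected percolation \cite{McD}.

\begin{lemma}\label{lem:directed}
The triples $(\vec K_W,\vec K_B,n_B)$ and $(K_W,K_B,k_B)$ have the same law under the respective product measures.
\end{lemma}
\begin{proof}
We grow a set $A$, starting from $A=W$. Repeatedly examine a new arc from $V\setminus(A\cup B)$ into $A$, and add its tail to $A$ if it is open. When no such arc remains, $A=\vec K_W$. Add $B$ and continue, obtaining $\vec K_B$. After that, whenever the growth stops, add the first vertex outside $A$ in the depth-first order, call it a root, and continue.

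The choice of a root depends only on arcs whose tails lie in $A$. Hence every arc is fresh when the growth examines it. At most one arc of each edge is examined. We may therefore regard the examined arcs as undirected edges, and the arcs used to choose roots as auxiliary randomness. The procedure then finds $K_W$, $K_B$, and the other clusters one at a time. So the number of roots corresponds to $k_B$.

When a root is chosen, $A$ contains $B$ and all earlier vertices, and no open arc enters $A$. Thus a root reaches neither $B$ nor an earlier vertex. Every other vertex of $V\setminus B$ reaches $B$ or an earlier root. Finally, an open arc leaving a search subtree ends in $B$ or at an earlier vertex. The roots are therefore exactly the loose vertices.
\end{proof}

\subsection{The search}

A \emph{call at $x$ in the environment $B$} is defined recursively. If $x\in B$, the call is \emph{blocked} and returns the empty set. Otherwise it performs \emph{trials} as follows.

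\begin{enumerate}
\item Set $S=\{x\}$. Sample the arcs $(x,y)$ in order, with fresh randomness. For each open arc, issue a call at $y$ in the environment $B\cup S$, and add the set that it returns to $S$.
\item The trial is \emph{anchored} if some call issued during it, at any depth, is at a vertex of $B$. An anchored trial is accepted. Otherwise a coin accepts the trial with probability $q$ and discards it with probability $\tau$.
\item If the trial is accepted, the call returns $S$. If it is discarded, a new trial begins.
\end{enumerate}

A call at a vertex of $B$ anchors all trials in progress, so it is never discarded. By \emph{successive calls} at a list of vertices we mean that each returned set is added to the environment of the later calls.

\begin{lemma}\label{lem:search}
Let $x\notin B$. Let $\eta$ be a possible record of the arcs leaving a returned set $S$, with product weight $\PP(\eta)$ and with $n(\eta)$ loose vertices. The call at $x$ returns $\eta$ with probability
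\begin{equation}\label{eq:law}
\PP(\eta)\,q^{n(\eta)}\,Z(B\cup S)/Z(B).
\end{equation}
Each of its trials is accepted with probability $Z(B)/Z(B\cup x)$. For $W\subseteq B$, successive calls at a list $L$ produce a call at $W$ with probability $\phi^B(K_W\cap L\ne\varnothing)$.
\end{lemma}
\begin{proof}
We use induction on $|V\setminus B|$. The ratios belonging to the calls issued by one trial telescope. Hence the trial produces $\eta$ with probability
\[
\PP(\eta)\,q^{n(\eta)-\one_{\{x\text{ loose}\}}}\,Z(B\cup S)/Z(B\cup x),
\]
and acceptance supplies the factor $q^{\one_{\{x\text{ loose}\}}}$. Start the depth-first search of Lemma~\ref{lem:directed} at $x$. Applying that lemma to $B$ and to $B\cup S$ gives
$\sum_\eta\PP(\eta)q^{n(\eta)}Z(B\cup S)=Z(B)$.
This proves the first two assertions.

By \eqref{eq:law}, successive calls at all vertices generate the arcs with law proportional to $q^{n_B}$ times the product measure. Put $L$ first in the order. Its calls produce a call at $W$ exactly when $L$ meets $\vec K_W$. Lemma~\ref{lem:directed} completes the proof.
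\end{proof}

\begin{remark}\label{rem:polymer}
The acceptance probability can be rewritten as the polymer recursion
\[
Z(B)=Z(B\cup x)-\tau\sum_{S\ni x,\ S\cap B=\varnothing}w_x(S)\,Z(B\cup S).
\]
Here $w_x(S)\ge0$ is the sum of $\PP(\eta)q^{n(\eta)-1}$ over unanchored trials with set $S$. Suppose that $G$ is $\Delta$-regular and that $S$ is an induced path of length $\ell$ starting at $x$. With $s=1-p$, the activity $-\tau w_x(S)$ equals
$(q-1)s^{\Delta(\ell+1)}\bigl(p(p+qs)/s^2\bigr)^\ell$.
This is the shortest-path term of \cite{TZ}.
\end{remark}

\subsection{Monotonicity in the environment}

\begin{lemma}\label{lem:monotone}
Fix $W$, and let $f$ be an increasing function on edge sets. For $B\supseteq W$ put $F(B)=\phi^B[f(C_W)]$, where $C_W$ is defined relative to $B$. For $u\notin B$,
\[
F(B\cup u)\le F(B),\qquad \phi^B[f(C_W)\mid u\nlr B]\le F(B).
\]
Moreover, $F(B)$ is nonincreasing in the parameter of any edge from $u$ to $B\setminus W$.
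\end{lemma}
\begin{proof}
Condition on $K_W$ and on the edges not inside it. The edges inside then form percolation conditioned to join every vertex of $K_W$ to $W$. We may therefore replace $f(C_W)$ by its conditional mean $\bar f(K_W)$, and the function $\bar f$ does not depend on $B$.

Use Lemmas~\ref{lem:directed} and~\ref{lem:search}, with the first call at $u$. The event $u\notin\vec K_B$ says that no open arc leaves the returned set $S$. On this event $\vec K_W$ is unchanged if $B$ is replaced by $B\cup S$. The remaining arcs are generated in the environment $B\cup S$. Hence
\begin{equation}\label{eq:mixture}
F':=\phi^B[f(C_W)\mid u\nlr B]\ \text{ is an average of values }F(B\cup S)\text{ with }u\in S.
\end{equation}
Argue by downward induction on $B$. The induction hypothesis and \eqref{eq:mixture} give $F'\le F(B\cup u)$.

Let $F''$ be the $\phi^{B\cup u}$-expectation of $f(C_W)$, with $C_W$ still defined relative to $B$. Forbidding paths through $u$ can only shrink $C_W$, so $F(B\cup u)\le F''$. The measure $\phi^{B\cup u}$ is $\phi^B$ tilted by $q^{-\one_{\{u\nlr B\}}}$. Therefore
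\[
F''=\frac{F(B)+tF'}{1+t},\qquad t=\frac{\tau}{q}\,\phi^B(u\nlr B).
\]
Together with $F'\le F''$, this gives $F'\le F(B\cup u)\le F''\le F(B)$.

For the last assertion, delete the edge in question. Conditioning it to be closed gives the value $F(B)$ of the smaller graph, and conditioning it to be open gives $F''$. Its probability of being open increases with its parameter.
\end{proof}

\subsection{The search on the lattice}\label{subsec:lattice}

We now run calls on $\Z^d$ in finite environments, with a translation-invariant order of the arcs. The ghost belongs to every environment and is omitted from the notation. An open arc to the ghost is a \emph{mark}. Thus each trial is marked with probability $a$, and a mark anchors all trials in progress. The position of the ghost arc in the order affects only the time at which the mark is revealed. We do not count marks as calls.

Let $T$ be the total number of trials, at all depths, in the call at $0$ in the empty environment. Put
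\[
\chi(p,h):=\EE_{p,h}[T].
\]
A call on $\Z^d$ agrees with the call in which $\Lambda_n^c$ is added to the environment until it first reaches $\Lambda_n^c$. A call confined to a finite set ends almost surely. Lemma~\ref{lem:search} therefore gives
\begin{equation}\label{eq:thetaM}
\theta(p)=\PP_{p,0}(T=\infty),\qquad
M(p,h)=\PP_{p,h}(\text{a mark occurs})=1-\EE_{p,0}[e^{-hT}]\quad(h>0).
\end{equation}
In particular, $M\ge a$, and $M(p,h)\downarrow\theta(p)$ as $h\downarrow0$.

A history with $T$ trials involves $O(T)$ binary choices. Hence $M$ is analytic for $h>0$, and its derivatives can be computed term by term. Also $\partial_hM>0$.

As a test field we use a second ghost, whose marks are called \emph{green} and have probability $\gamma$. We always stop at the first green mark. Let $v(B,L)$ be the probability that successive calls at $L$, starting in the environment $B$, produce a green mark.

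\begin{lemma}\label{lem:lattice}
\begin{enumerate}
\item[(a)] The function $v(B,L)$ does not depend on the order of $L$. It is nondecreasing in $L$, and nonincreasing in $B$ and in $h$.
\item[(b)] In every environment, a call contains a mark with probability at most $M$, and its expected total number of trials is at most $\chi(p,h)$. The function $\chi(p,\cdot)$ is nonincreasing.
\item[(c)] Suppose that $\chi(p,h)<\infty$. Let $H(z)$ be the expected number of calls at $z$ within the call at $0$ in the empty environment. Blocked calls and the initial call are included. Then $H$ has the symmetries of the lattice. In any environment, a call at $x$ contains on average at most $H(z-x)$ calls at $z$. Its expected number of own trials is at most
\[
N:=(1-\tau M)/q,
\]
with equality in the empty environment. Finally,
\begin{equation}\label{eq:decay}
\sum_{|z|_1\ge n}H(z)\le\|H\|_1\bigl(1-\|H\|_1^{-1}\bigr)^n,\qquad \|H\|_1=1+\lambda\chi .
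\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
The stopped process is almost surely finite, so $v$ is the limit of its finite-volume versions. Part (a) follows from Lemmas~\ref{lem:search} and~\ref{lem:monotone}, with $W$ the green ghost.

Taking $h=0$ and $\gamma=a$ in (a) gives the first claim of (b). Dividing $v(B,\{x\})$ by $\gamma$ and letting $\gamma\downarrow0$ gives the other two.

In (c) all calls are almost surely finite. We may thus repeat this argument with green marks at a single vertex. It shows that the expected number $g^B(x,z)$ of trials at $z$ is largest for $B=\varnothing$. It also shows that $g^\varnothing(0,\cdot)$ is symmetric, since the finite-volume probabilities do not depend on the order of the arcs. Each trial issues a call at a given neighbor with probability $p$. This proves the claims about $H=\delta_0+\lambda D*g^\varnothing(0,\cdot)$.

If one trial is anchored with probability $\alpha$, the expected number of trials is $N^B=1/(q+\tau\alpha)$. The accepted trial is anchored with probability $\alpha N^B$, and $qN^B=1-\tau\alpha N^B$. Couple the call with a call in the empty environment until it first reaches $B$. This shows that $\alpha N^B\ge M$, with equality for $B=\varnothing$.

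Let $t_n$ be the expected number of calls at depth at least $n$. Then $t_n\le\|H\|_1(t_n-t_{n+1})$, which gives \eqref{eq:decay}.
\end{proof}

\section{Sharpness in the external field}\label{sec:field}

The result of this section holds in every dimension.

\begin{proposition}\label{prop:field}
If $\theta(p)=0$, then $\chi(p,h)<\infty$ for every $h>0$.
\end{proposition}

Fix $0<a_1<a_2<1$, and let $a\in[a_1,a_2]$ and $\gamma\in(0,1/2]$. Constants in this section may depend on $d,p,q,a_1,a_2$. Write $m=m(a,\gamma)=v(\varnothing,\{0\})$. Like $M$, this function is analytic.

Divide each trial into at most $2d+3$ \emph{steps}, in the following order: the green mark, the $2d$ arcs, the ordinary mark, and the coin. Let $\sigma_t$ be the state of the process after $t$ steps.

\subsection{The cost of anchoring}

The trials in progress in a state $\sigma$ form a stack, with levels $0,\dots,n$. Let $\cV(\sigma)$ be the probability of a green mark, starting from $\sigma$. Let $\sigma^{(j)}$ be obtained by declaring the trials below level $j$ to be anchored. Put
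\[
\sigma^*:=\sigma^{(n+1)},\qquad \Gamma(\sigma):=\cV(\sigma)-\cV(\sigma^*).
\]

Suppose that every trial on the stack of a state $\rho$ is anchored. Then $\cV(\rho)=\EE\,v(B,L)$, where $B$ is the explored set and $L$ lists the heads of the open arcs that remain to be sampled. Write $\rho\oplus x$ for $\rho$ with a call at $x$ inserted, and $\rho+S$ for $\rho$ with $S$ added to $B$. For $x\in S$,
\begin{equation}\label{eq:anchored}
\cV(\rho+S)\le\cV(\rho)\le\cV(\rho\oplus x)\le\cV(\rho+S)+|S|\,m .
\end{equation}
The first two inequalities are Lemma~\ref{lem:lattice}(a). For the third, use $v(B,L\cup x)\le v(B,L\cup S)$ and make the calls at $S$ first. They produce a green mark with probability at most $|S|m$, and they leave an environment containing $B\cup S$.

Call a trial $\tr$ \emph{free} if it ends unanchored, before any green mark. Let $x$ be its vertex and $S(\tr)$ its final set. Let $\rho$ consist of the levels below $\tr$, all declared anchored. Define
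\begin{equation}\label{eq:Psi}
\Psi(\tr):=\cV(\rho\oplus x)-\cV(\rho+S(\tr))\in\bigl[0,\,m|S(\tr)|\bigr].
\end{equation}

\begin{lemma}\label{lem:levels}
Let $\tr_j$ be the trial at level $j$ of $\sigma$. Then
\[
\cV(\sigma^{(j)})-\cV(\sigma^{(j+1)})=\tau\,\EE_\sigma[\Psi(\tr_j);\ \tr_j\text{ is free}]\ge0 .
\]
Summing over $j$ gives $\Gamma(\sigma)$.
\end{lemma}
\begin{proof}
Until $\tr_j$ reaches its coin, the processes from $\sigma$, $\sigma^{(j)}$ and $\sigma^{(j+1)}$ evolve identically. The last two differ afterwards only if $\tr_j$ is free and the coin discards it. In that case their states are $\rho\oplus x$ and $\rho+S(\tr_j)$.
\end{proof}

\begin{lemma}\label{lem:square}
We have $\EE\sum_t\Gamma(\sigma_t)^2\le Cm\,(-\partial_am)$.
\end{lemma}
\begin{proof}
An ordinary mark replaces a state by its anchored version. Hence $-\partial_am$ is at least the expected sum of $\Gamma(\sigma_t)$ over the times $t$ that immediately follow an unsuccessful mark step. A free trial $\tr$ is on the stack at no fewer than $|S(\tr)|$ such times. Lemma~\ref{lem:levels} and \eqref{eq:Psi} give
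\begin{equation}\label{eq:derivative-a}
-m\,\partial_am\ge\tau m\,\EE\sum_{\tr\text{ free}}|S(\tr)|\Psi(\tr)\ge\tau\,\EE\sum_{\tr\text{ free}}\Psi(\tr)^2 .
\end{equation}

Starting from $\sigma$, let $R_j$ be the number of mark steps until $\tr_j$ ends. These numbers are distinct. If $\tr_j$ is free, then all $R_j$ of those steps fail. With $b=(1-a)^{-1/2}$, it follows that
\[
\EE_\sigma\sum_j\one_{\{\tr_j\text{ free}\}}\,b^{R_j}\le\sum_{r\ge0}b^r(1-a)^r\le C .
\]
Lemma~\ref{lem:levels} and the Cauchy--Schwarz inequality now give
\[
\Gamma(\sigma)^2\le C\,\EE_\sigma\sum_j\one_{\{\tr_j\text{ free}\}}\,b^{-R_j}\Psi(\tr_j)^2 .
\]
Put $\sigma=\sigma_t$, sum over $t$, and group the terms by the free trial involved. If $R$ mark steps remain before that trial ends, then at most $(2d+3)(R+1)$ steps remain in all. So the factors $b^{-R}$ belonging to one trial have a bounded sum. The result follows from \eqref{eq:derivative-a}.
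\end{proof}

\subsection{A differential inequality}

We obtain an Aizenman--Barsky inequality from a variance decomposition, in the spirit of \cite{DRT}.

\begin{lemma}\label{lem:AB}
We have $m(1-m)\le\gamma\,\partial_\gamma m-Cm\,\partial_am$.
\end{lemma}
\begin{proof}
The martingale $\cV(\sigma_t)$ starts at $m$ and ends in $\{0,1\}$. Thus $m(1-m)$ is the expected sum of the conditional variances of its steps.

At a green step, let $\cV'$ be the value after failure. The variance is at most $\gamma(1-\cV')$, and these bounds have expected sum $\gamma\,\partial_\gamma m$.

Every other step leads from a state $\sigma$ to one of two states $\sigma',\sigma''$, each with probability at least $c$. We claim that
\begin{equation}\label{eq:increment}
|\cV(\sigma')-\cV(\sigma'')|\le C\bigl(\Gamma(\sigma)+\Gamma(\sigma')+\Gamma(\sigma'')\bigr).
\end{equation}
Given this, Lemma~\ref{lem:square} finishes the proof.

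At a mark step, or at an arc leading to an explored vertex, the two outcomes have the same anchored version. So \eqref{eq:increment} holds.

At a coin step, both outcomes have value at least $\cV(\sigma^*)$, by Lemma~\ref{lem:levels} and \eqref{eq:anchored}. Their weighted average exceeds $\cV(\sigma^*)$ by $\Gamma(\sigma)$. So \eqref{eq:increment} holds again.

Finally, consider an arc to an unexplored vertex $y$. Let $\sigma'$ be the open outcome, and put $\rho=(\sigma'')^*$. By Lemma~\ref{lem:levels},
\[
0\le\cV(\sigma')-\cV(\rho\oplus y)\le\Gamma(\sigma'),\qquad \cV(\sigma'')-\cV(\rho)=\Gamma(\sigma'').
\]
With probability $(1-\gamma)(1-p)^{2d}(1-a)\ge c$, the new trial at $y$ is free with set $\{y\}$. Lemma~\ref{lem:levels} and \eqref{eq:anchored} therefore give
\[
0\le\cV(\rho\oplus y)-\cV(\rho)\le\cV(\rho\oplus y)-\cV(\rho+\{y\})\le C\,\Gamma(\sigma').
\]
This proves \eqref{eq:increment}.
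\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:field}]
By monotonicity in $h$, it suffices to treat the field with $a=a_2$. Put $u=m/\gamma$. Lemma~\ref{lem:AB} says that $-\gamma\,\partial_\gamma\log u\le m-C\partial_am$. Integrate against $da\,d\gamma/\gamma$ over $[a',a'']\times[\gamma_1,1/2]$, where $a_1\le a'<a''\le a_2$. Since $m$ decreases in $a$ and $u(a,1/2)\le2$,
\begin{equation}\label{eq:integrated}
(a''-a')\log\frac{u(a'',\gamma_1)}2\le C\int_{\gamma_1}^{1/2}m(a',\gamma)\,\frac{d\gamma}\gamma .
\end{equation}

We have $m(a_1,\gamma)\le m(0,\gamma)\to\theta(p)=0$ as $\gamma\downarrow0$. Take $a'=a_1$ and $a''=(a_1+a_2)/2$. The right side of \eqref{eq:integrated} is then $o(\log(1/\gamma_1))$, so $m(a'',\gamma)\le\sqrt\gamma$ for small $\gamma$.

Now apply \eqref{eq:integrated} on $[a'',a_2]$. Its right side is bounded, and hence so is $u(a_2,\gamma)$. As $\gamma\downarrow0$, this quantity increases to $\EE[T]$.
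\end{proof}

\section{Diagram estimates and the infrared bound}\label{sec:infrared}

In this section $\chi(p,h)<\infty$. Put $P:=D*H$, so that $D\le P$, and define
\[
\cF:=\max\Bigl\{\lambda N,\ \sup_k|\hat H(k)|(1-\hat D(k)),\ \sup_k|\Delta\hat H(k)|(1-\hat D(k))^2\Bigr\}.
\]
Here $\Delta$ is the Laplacian in $k$. Note that $\lambda\le\lambda N$.

\begin{proposition}\label{prop:infrared}
If $d\ge d_0(q)$ and $\chi(p,h)<\infty$, then $\cF\le750$ and $\lambda N\le1+C\eps$.
\end{proposition}

\subsection{Trees and ears}

The calls form a rooted tree. The children of a call are the calls issued by all of its trials, including discarded ones. Given finitely many calls, called \emph{witnesses}, consider the subtree spanned by them and the root. Suppress every vertex of it that has exactly one child and is neither the root nor a witness. We call the result their \emph{skeleton}.

The following is a tree-graph inequality of Aizenman--Newman type \cite{AN}. Its constant depends only on $q$ and on an upper bound for $\lambda$.

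\begin{lemma}[Tree bound]\label{lem:tree}
Fix a skeleton with $n$ vertices, each with at most ten children, and fix their positions in $\Z^d$. In any environment, its expected number of occurrences is at most $C^n\prod_eP(x_e)$, where $x_e$ is the displacement along the edge $e$. Moreover:
\begin{enumerate}
\item[(a)] If $e$ must join a call to one of its children, $P(x_e)$ may be replaced by $D(x_e)$. If nothing else is required of that call, its constant may be taken to be $\lambda N$.
\item[(b)] Suppose that a given skeleton vertex must also have a marked trial, or a child outside the spanned subtree whose call contains a mark. The bound then gains a factor $CM$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a call at $x$. Sample in advance the coins, arcs and marks of its own trials. Only the trials up to the first accepting coin can occur, and their number is geometric with parameter $q$. Hence the expected number of ordered $r$-tuples of distinct potential children at $y_1,\dots,y_r$ is at most $C\prod_iD(y_i-x)$, for $r\le11$.

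These children are run one after another. Given the past, each is a call in some finite environment. By Lemma~\ref{lem:lattice}, a child at $y$ contains on average at most $H(z-y)$ calls at $z$. Each of these is again, given its past, a call in some environment. Take conditional expectations from the last child to the first, and use induction on the skeleton. This gives the main bound.

Part (a) follows because a call has on average at most $\lambda ND(y-x)$ children at $y$. For (b), a trial is marked with probability $a\le M$, and a child contains a mark with conditional probability at most $M$.
\end{proof}

\begin{remark}\label{rem:robust}
The proof uses only that each call has, given its past, the law of a call in some finite environment. The bound therefore survives if some calls are run in an altered environment.

It also survives if, once the tree is complete, we attach a bounded number of new families of children to each ancestor of a witness. A family may come from finishing a trial with fresh randomness, or from further trials. Indeed, first take the conditional expectation over the new families. Then treat the ancestors that are used as additional witnesses.
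\end{remark}

Requiring two witnesses to have the same position turns a skeleton into a graph with cycles. We call it a \emph{diagram}, and we call its edges \emph{lines}. An \emph{ear} is a nonempty path whose interior vertices are new and whose endpoints, possibly equal, are already present.

\begin{lemma}[Ear bound]\label{lem:ears}
Suppose that $\cF\le1000$ and $d>52$. Let a diagram be built from one vertex by adding pendant $D$-lines and $r$ ears, each with at most twelve $P$- or $D$-lines. Fix the position of any one vertex. The sum over the other positions of the product of the lines is at most $(C\eps)^r$. The same holds if one line is multiplied by $|x_e|^2$.
\end{lemma}
\begin{proof}
By translation invariance we may fix the initial vertex. Sum out the pieces in reverse order. A pendant line contributes one. An ear contributes at most the supremum of the convolution of its lines.

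We have $D\le P$, $|x|^2D=D$, and $|x|^2P\le2P+2D*(|x|^2H)$. By Fourier inversion, each such supremum is at most
\[
C\int\frac{|\hat D(k)|}{(1-\hat D(k))^{13}}\,\frac{dk}{(2\pi)^d}
\le\frac C{\sqrt{2d}}\Bigl(\int(1-\hat D(k))^{-26}\,\frac{dk}{(2\pi)^d}\Bigr)^{1/2}.
\]
The last integral is finite for $d>52$. It is nonincreasing in $d$ by Jensen's inequality, because $1-\hat D$ is an average of $d$ independent copies of $1-\cos k_1$.
\end{proof}

\subsection{The expansion}

\begin{lemma}\label{lem:lace}
If $\cF\le1000$ and $d$ is large, there is a function $\Pi$ such that
\begin{equation}\label{eq:lace}
H=\delta_0+(\lambda ND+\Pi)*H,\qquad \sum_x(1+|x|^2)|\Pi(x)|\le C\eps .
\end{equation}
\end{lemma}
\begin{proof}
For a call at $x$ in the environment $B$, let $\kappa^B(x;K,y)$ be the expected number of children at $y$ that are issued while the current set of the trial equals $K$. Such a child has environment $B\cup K$.

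A \emph{path} $\pi$ from $x_0$ is a sequence $(K_1,x_1),\dots,(K_n,x_n)$. Put $K(\pi)=\bigcup_iK_i$ and
\[
w^A(\pi):=\prod_{i=1}^n\kappa^{A\cup K_1\cup\dots\cup K_{i-1}}(x_{i-1};K_i,x_i).
\]
The sum of $w^A(\pi)$ over paths from $x$ to $z$ is the expected number $H^A(x,z)$ of calls at $z$ within a call at $x$ in the environment $A$. For $n\ge1$, let $\pi^-$ be $\pi$ without its last step, and put
\[
\Delta^A(\pi):=w^A(\pi^-)\,\bigl(\kappa^{A\cup K(\pi^-)}-\kappa^{K(\pi^-)}\bigr)(x_{n-1};K_n,x_n).
\]
Telescoping the difference $w^A-w^\varnothing$ gives
\begin{equation}\label{eq:telescope}
H^A(x,z)=H(z-x)+\sum_{\pi\text{ from }x}\Delta^A(\pi)\,H^{K(\pi)}(x_n,z).
\end{equation}

Start from $H(z)=\delta_0(z)+\sum_{K,y}\kappa^\varnothing(0;K,y)H^K(y,z)$, and apply \eqref{eq:telescope} repeatedly. Note that $\sum_K\kappa^\varnothing(0;K,\cdot)=\lambda ND$. We obtain the identity in \eqref{eq:lace}, with $\Pi=\sum_{r\ge1}\Pi_r$ and
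\[
\Pi_r(x):=\sum w^\varnothing(\pi_0)\prod_{i=1}^r\Delta^{K(\pi_{i-1})}(\pi_i).
\]
The sum is over consecutive paths $\pi_0,\dots,\pi_r$ leading from $0$ to $x$, where $\pi_0$ has one step. The estimates below show that the series converges absolutely. Since $H^A(x,z)\le H(z-x)$, they also show that the remainder of the iteration tends to zero.

Calls at the same vertex in the environments $B$ and $A\cup B$ agree until some call, possibly the initial one, is placed in $A$. Hence $|\kappa^{A\cup B}-\kappa^B|$ is at most the sum, over the two environments, of the expected number of children issued after that moment. This is the cancellation: the last call $z_i$ that issues a child in $\pi_i$ must contain a call $t_i$ located in $K(\pi_{i-1})$. Every vertex of $K(\pi_{i-1})$ is the position of some call $u_{i-1}$ belonging to piece $i-1$.

Apply Lemma~\ref{lem:tree} and Remark~\ref{rem:robust} to each piece. The witnesses of piece $i$ are $z_i$, its chosen child, $t_i$ and $u_i$. The chosen child starts piece $i+1$. There are at most $C^r$ possible skeletons, and we identify the positions of $t_i$ and $u_{i-1}$.

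For $i=1,\dots,r$, the $i$th ear starts where the branch to $u_{i-1}$ leaves the part already built. It follows this branch, passes from $t_i$ back to $z_i$ and to the start of piece $i$, and ends at $z_{i-1}$. It contains the last step of $\pi_{i-1}$, so it is nonempty. It is subdivided only by the branch to $u_i$, so it has at most five lines. The last step of $\pi_r$ is a pendant $D$-line.

The endpoint $x$ is a sum of at most $Cr$ displacements $x_e$, so $|x|^2\le Cr\sum_e|x_e|^2$. Lemma~\ref{lem:ears} gives $\sum_x(1+|x|^2)|\Pi_r(x)|\le Cr^2(C\eps)^r$. Summing over $r$ completes the proof.
\end{proof}

\subsection{The bootstrap}

\begin{proof}[Proof of Proposition~\ref{prop:infrared}]
Suppose first that $\cF\le1000$. Take $d$ so large that the bound in \eqref{eq:lace} is at most $1/10$. Then $\hat H=1/A$, where $A=1-\lambda N\hat D-\hat\Pi$. In particular, $\Pi$ inherits the symmetries of $H$. Since $A(0)>0$, we get $\lambda N\le1+C\eps\le1.1$.

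For a nonnegative function $f$ with the lattice symmetries,
\[
\sum_x(1-\cos k\cdot x)f(x)\le(1-\hat D(k))\sum_x|x|^2f(x).
\]
To see this, average over sign changes, use $1-\prod_i\cos k_ix_i\le\sum_ix_i^2(1-\cos k_i)$, and average over permutations.

If $\lambda N\ge1/2$, this gives $A(k)\ge A(k)-A(0)\ge0.4(1-\hat D(k))$. If $\lambda N<1/2$, then $A\ge0.4\ge0.2(1-\hat D)$. Furthermore, $|\Delta A|\le1.2$, and the Cauchy--Schwarz inequality gives $|\nabla A|^2\le2(1.2)^2(1-\hat D)$. Therefore
\[
|\hat H|\le\frac5{1-\hat D},\qquad
|\Delta\hat H|\le\frac{|\Delta A|}{A^2}+\frac{2|\nabla A|^2}{A^3}\le\frac{750}{(1-\hat D)^2}.
\]
Thus $\cF\le1000$ implies $\cF\le750$.

Now move the parameters. First keep $a=1$ and raise the edge parameter from $0$ to $p$. Then lower $a$ to its given value. When $a=1$ no trial is discarded, so $T$ is the size of a directed percolation cluster and increases with the edge parameter. By Lemma~\ref{lem:lattice}(b), $\chi$ is at most $\chi(p,h)$ along the whole route.

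By Lemma~\ref{lem:tree}, the number of calls has a bounded second moment along the route. Expectations restricted to $\{T\le n\}$ are polynomials in the parameters. Hence $N$ and each $H(x)$ are continuous. The uniform decay \eqref{eq:decay} then makes $\cF$ continuous. Initially $H=\delta_0$ and $\cF=2$, so $\cF$ never exceeds $750$.
\end{proof}

\section{Cancellation and the derivative in the edge parameter}\label{sec:derivative}

Assume that $d\ge d_0(q)$, $h>0$, $\chi(p,h)<\infty$ and $M\le1/2$. In this section marks are revealed at the start of each trial, and the process is stopped at the first mark. Let $U(\sigma)$ be the probability of no further mark from the state $\sigma$. By \eqref{eq:thetaM},
\begin{equation}\label{eq:X}
X:=\partial_hM=\EE[T;\text{ no mark}]=\EE\sum_{\text{trials}}U(\text{state at the start of the trial}).
\end{equation}
At a step that samples a lattice arc, let $\sigma^1$ and $\sigma^0$ be the open and closed outcomes. Put
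\[
\Sigma_1:=\EE\sum_{\text{arc steps}}U(\sigma^1),\qquad \Sigma_0:=\EE\sum_{\text{arc steps}}U(\sigma^0).
\]
Then
\begin{equation}\label{eq:Sigma}
\partial_pM=\Sigma_0-\Sigma_1,\qquad p\Sigma_1+(1-p)\Sigma_0=2dX .
\end{equation}
Indeed, $p\Sigma_1$ and $(1-p)\Sigma_0$ are the expected numbers of open and closed arcs on the event that no mark occurs.

\subsection{The effect of one more call}

If the additional call did not interact with the rest of the search, we would have $U(\sigma^1)=(1-M)U(\sigma^0)$. The next lemma bounds the error. It is essential that the bound retains both factors $M$ and $X$.

\begin{lemma}\label{lem:one-call}
We have $\Sigma_1-(1-M)\Sigma_0\le2d\,C\eps\,MX$.
\end{lemma}
\begin{proof}
Fix an arc step. Let the calls on the stack be $z_0,\dots,z_n$, with environments $B_0\subset\dots\subset B_n$. Let $B_{n+1}$ be the whole explored set, and let $y$ be the head of the arc. We call the current trials of $z_0,\dots,z_n$ the \emph{old} trials, and the history up to this step the \emph{ascent}.

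\smallskip\noindent\emph{Step 1: a coupling.}
A \emph{descent} is the continuation of the search in which we do not stop at marks and marks do not anchor the old trials. All new calls follow the usual rules. Up to its first mark, a descent agrees with the true process. It finishes the old trials in the order $n,n-1,\dots,0$. If one of them is discarded, the further trials at that vertex form an ordinary call.

Sample coins $\xi_0,\dots,\xi_n$ for the old trials. Let $\cD$ be a descent from $\sigma^0$ that uses these coins. Let $Y$ be an independent call at $y$ in the empty environment, and let $S$ be the set it returns. We build a descent $\cD'$ from $\sigma^1$ with the same coins. It copies $Y$ and then $\cD$, until the first \emph{conflict} of one of two kinds.
\begin{enumerate}
\item[(i)] A call of $Y$, possibly the initial one, is at a vertex of $B_{n+1}$. Let $j_0$ be such that this vertex lies in $B_{j_0+1}\setminus B_{j_0}$.
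\item[(ii)] A call of $\cD$ is at a vertex of $S$, before any old trial has been discarded. Let $j_0$ be the highest level whose old trial is still in progress.
\end{enumerate}
Until a conflict occurs, the copied moves are legitimate moves of $\cD'$. After a conflict, $\cD'$ uses fresh randomness apart from the coins $\xi_k$.

Let $J$ be the highest level $k\le j_0$ at which the old trial is discarded in both descents. If there is none, put $J=-1$. A call that anchors a level below $J$ from within the old trial at level $J$ would also anchor level $J$. So after this discard both descents are in the state $\sigma_J$ in which the old trial at level $J$ began. From then on we let $\cD'$ copy $\cD$ again. Put $U(\sigma_{-1})=1$.

The probability that neither $Y$ nor $\cD$ has a mark is $(1-M)U(\sigma^0)$. Without a conflict, $\cD'$ has a mark exactly when $Y$ or $\cD$ does. Let $\mathcal E$ be the event that there is a conflict, and that a mark occurs in $Y$ or in $\cD$ before the descents rejoin. Then
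\begin{equation}\label{eq:coupling}
U(\sigma^1)-(1-M)U(\sigma^0)\le\EE[U(\sigma_J);\mathcal E].
\end{equation}

Put $J_+=\max\{J,0\}$. Since $U(\sigma_0)=1-M\ge1/2$, we have $U(\sigma_J)\le2U(\sigma_{J_+})$. Sum \eqref{eq:coupling} over arc steps, and group the terms by the old trial at level $J_+$. By \eqref{eq:X}, it suffices to prove the following statement.

\begin{quote}
Given the state at the start of a trial $\tr$, the expected number of arc steps for which $\mathcal E$ occurs and $\tr$ is the old trial at level $J_+$ is at most $2d\,C\eps M$.
\end{quote}

For this upper bound we may let the ascent continue after marks.

\smallskip\noindent\emph{Step 2: the choice of witnesses.}
Place the ascent from $\tr$, the call $Y$, and both descents in one tree, rooted at $z_{J_+}$. The call $Y$ is a child of $z_n$. The sum over arc steps gives this child the weight $2dD$ in place of $\lambda D$. The calls made by $\cD'$ after the conflict descend from the $z_k$ or from ancestors of the conflicting call. The \emph{level} of a call is the largest $k$ such that it descends from, or equals, $z_k$.

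Every vertex of $B_{j+1}\setminus B_j$ is the position of a call of level $j$ in the ascent. An \emph{arrow} is a pair of calls at the same position, of the following form. Its \emph{target} is such a call of level $j\ge J_+$. Its \emph{source} is a blocked call of level $i>j$, made in the ascent or in a descent before they rejoin. The arrow \emph{spans} the levels $j+1,\dots,i$.

If $J_+<k\le j_0$, the old trial at level $k$ is accepted in at least one descent. Hence either $\xi_k$ accepts, or that trial is anchored and some arrow spans $k$. The target of this arrow has level at least $J_+$, since level $J$ is not anchored.

Start with $f=j_0$, and repeat the following while $f>J_+$.
\begin{itemize}
\item If some arrow spans $f$, select one whose target has the least level $j$, and replace $f$ by $j$.
\item Otherwise $\xi_f$ accepts. Call the step from $z_{f-1}$ to $z_f$ a \emph{bridge}, and replace $f$ by $f-1$.
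\end{itemize}
This produces a word in the letters ``arrow'' and ``bridge''. Say it has $r$ arrows and $s$ bridges.

Take as witnesses $z_n$, the initial call of $Y$, the two calls involved in the conflict, the selected sources and targets, and the calls $z_f$ for all values taken by $f$. On $\mathcal E$ there is also a marked trial. Take as a further witness the last call on the way to that trial which lies in the subtree spanned by the other witnesses. Lemma~\ref{lem:tree}(b) applies to this call.

\smallskip\noindent\emph{Step 3: the diagram.}
The conflict closes a cycle through $z_{j_0}$ that contains the line from $z_n$ to $y$. This is the first ear. Now read the word in order. A bridge adds a pendant $D$-line. An arrow selected at the value $f$, with target level $j$, adds an ear. This ear runs from the part already built to the source, from the target to $z_j$, and from $z_j$ to $z_f$. It is nonempty because $j<f$.

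Suppose that an arrow is selected at the value $f$. By minimality of its target, the source of every later arrow has level less than $f$. Consequently, each ear is subdivided only by the source of the next arrow and by the mark witness. So every ear has at most twelve lines. An arrow that directly follows a bridge has its source at the current level $f$, because level $f+1$ is not spanned. Thus each new witness, apart from the mark witness, can be attached in a bounded number of ways. A given word therefore has at most $C^{r+1}(r+s+1)$ skeletons.

Condition on the coins $\xi_k$, which are independent of the ascent. Apply Lemma~\ref{lem:tree} and Remark~\ref{rem:robust}. Each bridge contributes $q$ from its coin, and $\lambda N$ from Lemma~\ref{lem:tree}(a). The factor $\lambda N$ must be replaced by a constant only when the lower end of the bridge carries another branch or the mark. This happens at most $C(r+1)$ times, and we charge those constants to the ears.

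Lemma~\ref{lem:ears} applies, by Proposition~\ref{prop:infrared}. Put $z=\max\{1,\lambda N\}\le1+C\eps$. A given word contributes at most
\[
2d\,M\,(r+s+1)\,(C\eps)^{r+1}(qz)^s .
\]
For large $d$ we have $qz+C\eps\le(1+q)/2$. The sum over all words is therefore at most
\[
2d\,C\eps M\sum_{\ell\ge0}(\ell+1)(qz+C\eps)^\ell\le2d\,C\eps M .\qedhere
\]
\end{proof}

\subsection{Two differential inequalities}

The second inequality below is an entropy bound, of the kind used for percolation exponents in \cite{Hutchcroft}.

\begin{proposition}\label{prop:burgers}
Under the assumptions of this section,
\begin{align}
\partial_pM&\ge2d(1-C\eps)\,M\,\partial_hM,\label{eq:burgers}\\
M-h\,\partial_hM&\ge(1-C\eps)\,\frac\lambda2\,M^2\,\partial_hM.\label{eq:entropy}
\end{align}
\end{proposition}
\begin{proof}
By \eqref{eq:Sigma}, $\Sigma_0=2dX+p\,\partial_pM$. Lemma~\ref{lem:one-call} then gives $(1-pM)\partial_pM\ge2d(1-C\eps)MX$, which proves \eqref{eq:burgers}.

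Let $Q$ be the law of the search conditioned to have no mark. Its density with respect to $\PP_{p,0}$ is $e^{-hT}/(1-M)$. Put $p'=p\Sigma_1/(2dX)$. By \eqref{eq:Sigma} and \eqref{eq:burgers},
\[
p-p'=\frac{p(1-p)\,\partial_pM}{2dX}\ge p(1-p)(1-C\eps)M .
\]
Let $\mathcal L$ be the likelihood ratio of a finite history under $\PP_{p',0}$ with respect to $\PP_{p,0}$. Jensen's inequality gives
\[
1\ge(1-M)\,\EE_Q[\mathcal Le^{hT}]\ge(1-M)\exp\EE_Q[\log\mathcal L+hT].
\]
Here $(1-M)\EE_Q[T]=X$, and
\[
(1-M)\EE_Q[\log\mathcal L]=2dX\Bigl(p'\log\frac{p'}p+(1-p')\log\frac{1-p'}{1-p}\Bigr)\ge2dX\,\frac{(p-p')^2}{2p}.
\]
Since $-(1-M)\log(1-M)\le M$ and $p\le C\eps$, inequality \eqref{eq:entropy} follows.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Two criteria for a finite search}

\begin{lemma}\label{lem:criteria}
Let $h>0$ and $M=M(p,h)$.
\begin{enumerate}
\item[(a)] If $\mu:=\lambda M+\lambda^2M^2/(2a)<1$, then $\chi(p,h)\le M/(a(1-\mu))$.
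\item[(b)] If $(\lambda+1)(M+\lambda M^2/a)<1$, then $\chi(p,0)<\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Add $\Lambda_n^c$ to all environments. Let $\chi_n<\infty$ be the largest expected number of trials in any call. Reveal marks at the start of trials. The expected number of trials started up to the first mark is at most $M/a$.

For (a), the first mark anchors the whole stack. What remains is one call for each open arc of the stack that has not yet been sampled. Consider a trial started before any mark. It is marked itself with probability $a$, and then it leaves $\lambda$ such arcs on average. For each $i$, the first mark occurs inside the call along its $i$th arc with probability at most $pM$. It then leaves $(2d-i)p$ such arcs on average. The expected number of remaining calls is thus at most $(M/a)(a\lambda+\lambda^2M/2)=\mu$. Hence $\chi_n\le M/a+\mu\chi_n$.

For (b), run the search with $h=0$, and add marks of probability $a$ that anchor nothing. By the same count, the expected number of trials on the stack at the first mark is at most $(M/a)(a+\lambda M)$. Each of them leaves at most $\lambda$ calls on average, and at most one more if it is discarded. Hence $\chi_n\le M/a+(\lambda+1)(M+\lambda M^2/a)\chi_n$.

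In both cases, let $n\to\infty$ and use Fatou's lemma.
\end{proof}

\subsection{Level curves of the magnetization}

\begin{proposition}\label{prop:interval}
Let $d\ge d_0(q)$. Suppose that $\theta(p_0)=0$, and put $\lambda_0=2dp_0$. Then
\[
\lambda_0\le q+C\eps,\qquad M(p_0,h)\le C\sqrt{h/\lambda_0}\quad(h>0),\qquad
\chi(p,0)\le\frac C{\lambda_0-\lambda}\quad(p<p_0).
\]
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:field}, $\chi(p_0,h)<\infty$ for every $h>0$. Proposition~\ref{prop:infrared} gives $\lambda_0(1-\tau M)/q\le1+C\eps$. Letting $h\downarrow0$ proves the first claim.

The function $M(p_0,\cdot)$ maps $(0,\infty)$ increasingly onto $(0,1)$. Let $h_0(m)$ be its inverse. For $m\le1/2$, inequality \eqref{eq:entropy} says that the derivative of $h_0(m)/m$ is at least $(1-C\eps)\lambda_0/2$. Since this ratio is positive,
\begin{equation}\label{eq:h0}
h_0(m)\ge(1-C\eps)\,\lambda_0m^2/2\qquad(m\le1/2).
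\end{equation}
This proves the second claim.

Fix a small $m>0$. Consider any point $(p,h)$ with $p\le p_0$, $h\ge h_0(m)$ and $M(p,h)=m$. Since $a\le m$, the ratio $h/a$ is close to one. By \eqref{eq:h0} and the first claim, the quantity $\mu$ in Lemma~\ref{lem:criteria} satisfies
\begin{equation}\label{eq:mu}
\mu\le\lambda_0m+\frac ha\cdot\frac{\lambda_0}{1-C\eps}\le\frac{1+q}2,
\end{equation}
provided that $d$ is large and $m$ is small. Here we use $q<1$. By continuity, $\mu<1$ throughout a neighborhood of the point. So $\chi$ is finite and \eqref{eq:burgers} holds in that neighborhood.

Now follow the level curve $M(p,h(p))=m$ from $(p_0,h_0(m))$, in the direction of decreasing $p$. While $h(p)\ge h_0(m)$, the implicit function theorem and \eqref{eq:burgers} give
\[
h'(p)=-\frac{\partial_pM}{\partial_hM}\le-2d(1-C\eps)m .
\]
Thus $h(p)$ increases as $p$ decreases. It stays in the compact interval $[h_0(m),-\log(1-m)]$. The curve therefore extends to every $p\in(0,p_0)$, and
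\[
h(p)\ge(1-C\eps)\,m\,(\lambda_0-\lambda).
\]
Lemma~\ref{lem:criteria}(a) and \eqref{eq:mu} give $\chi(p,h(p))\le Cm/h(p)\le C/(\lambda_0-\lambda)$.

Finally let $m\downarrow0$, so that $h(p)\to0$. For each $n$, the expectation $\EE_{p,h}[T\wedge n]$ is continuous in $h$. The third claim follows.
\end{proof}

\subsection{From the search to limit measures}

The next lemma holds in every dimension. Let $\varrho(x)$ be the probability that the search with $h=0$ makes a call at $x$.

\begin{lemma}\label{lem:limits}
\begin{enumerate}
\item[(a)] Every limit measure $\phi$ satisfies $\phi(0\lr\infty)\ge\theta(p)$.
\item[(b)] If $\theta(p)=0$, there is exactly one limit measure $\phi_p$. It has no infinite cluster, and $\phi_p(0\lr x)\le\varrho(x)$.
\item[(c)] If $\chi(p,0)<\infty$, then $q\chi(p,0)\le\sum_x\phi_p(0\lr x)\le\chi(p,0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G$ be a finite multigraph that agrees with $\Z^d$ on a box containing $\Lambda_{n+1}$.

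For (a), put $W=V\setminus\Lambda_n$. The measure $\phi^\varnothing$ is $\phi^W$ tilted by $f=q^\nu$, where $\nu$ is the number of clusters meeting $W$. This $f$ is an increasing function of $C_W$. Lemma~\ref{lem:monotone}, with $B=W$ and $u=0$, gives
\[
\phi^\varnothing(0\nlr W)=\phi^W(0\nlr W)\,\frac{\phi^W[f\mid0\nlr W]}{\phi^W[f]}\le\phi^W(0\nlr W)\le1-\theta(p).
\]
Pass to the limit measure, and then let $n\to\infty$.

For (b), let $F$ be a finite set of edges and let $A$ be its set of endpoints. Since $Z_{G-F}(A)=Z_G(A)$,
\[
\phi^\varnothing(F\text{ is closed})=(1-p)^{|F|}\,\frac{Z_G(A)/Z_G(\varnothing)}{Z_{G-F}(A)/Z_{G-F}(\varnothing)}.
\]
By Lemma~\ref{lem:search}, both ratios are products of reciprocal acceptance probabilities. These belong to calls at vertices of $A$, in environments contained in $A$, and they lie in $[q,1]$.

Until it leaves $\Lambda_n$, such a call does not depend on $G$. By Lemma~\ref{lem:monotone}, a call at $u$ leaves $\Lambda_n$ with probability at most $\phi^{\Lambda_n^c}(u\lr\Lambda_n^c)$. On $G-F$ the same bound holds with the measure conditioned on $F$ being closed, which costs a factor depending only on $F,p,q$. Both bounds tend to zero. Thus the probability that $F$ is closed has the same limit for all sequences of graphs. This proves uniqueness.

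The measure $\phi^{\Lambda_n^c\cup x}$ is $\phi^{\Lambda_n^c}$ tilted by $q^{-\one_{\{x\nlr\Lambda_n^c\}}}$. Since $\theta(p)=0$, their total variation distance tends to zero. By Lemmas~\ref{lem:search} and~\ref{lem:monotone}, the probability $\phi^{\Lambda_n^c\cup x}(0\lr x\text{ in }\Lambda_n)$ increases to $\varrho(x)$. Hence
\begin{equation}\label{eq:two-point}
\lim_{n\to\infty}\phi^{\Lambda_n^c}(0\lr x\text{ in }\Lambda_n)=\varrho(x),
\end{equation}
and therefore $\phi_p(0\lr x)\le\varrho(x)$. This tends to zero as $|x|\to\infty$, because $T<\infty$ almost surely.

By uniqueness, $\phi_p$ is translation invariant, and it has finite energy. The Burton--Keane theorem \cite{BK} says that such a measure has at most one infinite cluster. Jensen's inequality then gives
\[
\phi_p(0\lr\infty)^2\le|\Lambda_n|^{-2}\sum_{x,y\in\Lambda_n}\phi_p(x\lr y)\longrightarrow0 .
\]

For (c), we have $\sum_x\varrho(x)\le\chi(p,0)<\infty$. A connection from $0$ to $x$ that leaves $\Lambda_r$ joins $0$ to some $y\in\Lambda_{r+1}\setminus\Lambda_r$. By \eqref{eq:two-point}, the limiting probability of this is at most $\sum_{y\notin\Lambda_r}\varrho(y)$. Hence $\phi_p(0\lr x)=\varrho(x)$, which gives the upper bound.

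For the lower bound, take $B=\Lambda_n^c$ and put a green edge of parameter $\gamma$ at $x$ only. Differentiate the last formula of Lemma~\ref{lem:search} at $\gamma=0$. The expected number of trials at $x$ equals
\[
\frac{Z(B\cup x)}{Z(B)}\,\phi^{B\cup x}(0\lr x\text{ in }\Lambda_n)\le\frac{\varrho(x)}q .
\]
Sum over $x$ and use Fatou's lemma.
\end{proof}

\subsection{The critical point and its exponents}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define
\[
p_c:=\sup\{p:\theta(p)=0\},\qquad\lambda_c:=2dp_c .
\]
A call has on average at most $\lambda/q$ children, so $\theta(p)=0$ when $\lambda<q$. Together with Proposition~\ref{prop:interval}, this gives $q\le\lambda_c\le q+C\eps$.

The same proposition shows that
\begin{equation}\label{eq:chi-upper}
\chi(p,0)\le\frac C{\lambda_c-\lambda}\qquad(p<p_c).
\end{equation}
In particular, $\theta(p)=0$ for every $p<p_c$. The proposition then gives $M(p,h)\le C\sqrt h$ for $p_c/2\le p<p_c$. Since $M$ is continuous in $p$,
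\begin{equation}\label{eq:M-upper}
M(p_c,h)\le C\sqrt h,
\end{equation}
and hence $\theta(p_c)=0$.

Part (i) now follows from Lemma~\ref{lem:limits}(b). Part (ii) follows from $\varrho\le H$ and \eqref{eq:decay}. Part (iii) follows from the definition of $p_c$ and Lemma~\ref{lem:limits}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponents}]
For $p>p_c$ we have $\chi(p,0)=\infty$, so the hypothesis of Lemma~\ref{lem:criteria}(b) fails. Letting $p\downarrow p_c$ gives $M(p_c,h)\ge c\sqrt h$ for $h\le1$. With \eqref{eq:M-upper}, this determines the order of the critical magnetization.

The derivative $\partial_pM$ is the covariance of the event that a mark occurs with the score of the arcs sampled up to the first mark. On average there are at most $2dM/a$ such arcs. The Cauchy--Schwarz inequality gives
\[
|\partial_\lambda\log M|\le\bigl(a\lambda(1-p)\bigr)^{-1/2}.
\]
Let $t=|\lambda-\lambda_c|\le q/2$ and $h=t^2$. Integrating from $\lambda_c$ to $\lambda$, we get $M(p,t^2)\asymp M(p_c,t^2)\asymp t$.

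If $p>p_c$, then $\theta(p)\le M(p,t^2)\le Ct$. If $p<p_c$, then \eqref{eq:thetaM} gives $\chi(p,0)\ge M(p,t^2)/t^2\ge c/t$. For $t>q/2$ both bounds are trivial. Combining the second bound with \eqref{eq:chi-upper} and Lemma~\ref{lem:limits}(c) proves the susceptibility estimate.

For $p<p_c$, Proposition~\ref{prop:infrared} gives $(H*H*H)(0)\le C$, and $\varrho\le H$. A call at $x$ is witnessed by a finite history, so $\varrho(x)$ is lower semicontinuous in $p$. Fatou's lemma gives $(\varrho*\varrho*\varrho)(0)\le C$ at $p_c$. Lemma~\ref{lem:limits}(b) completes the proof.
\end{proof}

\appendix
\section{Notation index}\label{sec:index}

\begin{center}\small
\begin{tabular}{@{}lll@{}}
\toprule
Symbol & Meaning & Location\\
\midrule
$Z(B)$, $\phi^B$ & Partition function and measure with $B$ wired & \eqref{eq:rc}\\
$\tau,\lambda,a,\eps$ & $1-q$, $2dp$, $1-e^{-h}$, $d^{-1/2}$ & \S\ref{sec:intro}\\
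$K_W$, $C_W$ & Vertices and open edges joined to $W$ off $B\setminus W$ & \S\ref{sec:search}\\
$T$, $\chi$ & Total number of trials and its mean & \S\ref{subsec:lattice}\\
$\theta$, $M$ & Probabilities of an infinite search and of a mark & \eqref{eq:thetaM}\\
$H$, $N$ & Mean number of calls at a site; mean number of own trials & Lemma~\ref{lem:lattice}\\
$\cV$, $\Gamma$, $\Psi$ & Green probability; cost of anchoring; gain from a discard & \S\ref{sec:field}\\
$P$, $\cF$, $\Pi$ & $D*H$; bootstrap function; expansion coefficient & \S\ref{sec:infrared}\\
$U$, $X$ & Probability of no further mark; $\partial_hM$ & \S\ref{sec:derivative}\\
$\varrho(x)$ & Probability of a call at $x$ when $h=0$ & Lemma~\ref{lem:limits}\\
\bottomrule
\end{tabular}
\end{center}

\section*{Statement of AI Use}
This paper, including its proofs, was written by an AI system. It has not been independently refereed.

\end{document}
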